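\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Hh}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\hh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
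\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}

\title{Almost Embedded Balls of Nearly Linear Radius in Higher-Rank Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a quotient of the symmetric space of a higher-rank simple Lie group by a discrete subgroup. Gekhtman, Machado, Solan and Yifrach showed that if $M$ has infinite volume, then it contains an embedded ball of radius $c\log^{(4)}R$ centred within distance $R$ of a basepoint. We prove that the radius can be taken to be $cR/\log R$ once an $\eps$-fraction of the ball is discarded. At the linear radius $cR$, the covering map is at most $R^\delta$-to-one outside an $\eps$-fraction of the ball, with $\delta$ arbitrarily small. The same holds at most points of every quotient of large finite volume $V$, with $R=\log V$, and there the linear radius is optimal up to the constant. As a by-product, the four logarithms in the bound for the injectivity radius itself are reduced to one.

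The proof uses the failure of adjacent root subgroups to commute. This concentrates a very small amount of entropy into a short range of scales, where it contradicts the Nevo--Zimmer theorem.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Embedded and almost embedded balls}

Let $G$ be a connected simple Lie group with trivial centre and real rank at least two. Let $X=G/K$ be its symmetric space, let $\Gamma\leq G$ be discrete, and put $M=\Gamma\backslash X$. Rigidity forces a large quotient $M$ to resemble $X$ near many of its points. For lattices of growing covolume this is the Benjamini--Schramm convergence theorem of \cite{7s}. In infinite covolume it is the theorem of Fraczyk and Gelander \cite{FG} that the injectivity radius is unbounded.

Rates valid for all $\Gamma$ were found by Gekhtman, Machado, Solan and Yifrach \cite{GMSY}, using their effective Nevo--Zimmer theorem \cite{QNZ}. Their Theorem~A concerns the $n$-th Ces\`aro average of the heat kernel. Unless $\vol M\leq Ce^{Cn}$, a proportion $1-\eps$ of this average has injectivity radius at least $c\log^{(m)}n$, where $m\geq4$ and $m=O(\eps^{-8})$. In infinite volume this yields embedded balls of radius $c\log^{(4)}R$ within distance $R$ of a basepoint. For lattices of covolume $V$ it yields Benjamini--Schramm convergence at the rate $(\log^*V)^{-1/8}$.

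The natural scale is much larger: $R$ in the first case and $\log V$ in the second. It is attained by congruence covers of a fixed compact manifold \cite[Theorem 1.12]{7s}, and is conjectured for all congruence lattices \cite{FHR}. We come within a logarithm of this scale for every discrete subgroup, provided that a small part of the ball may be ignored.

\begin{definition}
Let $x\in M$ have lift $\tilde x\in X$. The \emph{multiplicity} of a point $z\in B_T(\tilde x)$ is $\#\{\gamma\in\Gamma:\gamma z\in B_T(\tilde x)\}$. The ball $B_T(x)$ is \emph{$(m,\eps)$-embedded} if the points of multiplicity greater than $m$ make up at most an $\eps$-fraction of the volume of $B_T(\tilde x)$.
\end{definition}

Thus $B_T(x)$ is $(1,0)$-embedded exactly when $\inj(x)\geq T$. The volume of $B_T(x)$ is the integral over $B_T(\tilde x)$ of the reciprocal of the multiplicity. So an $(m,\eps)$-embedded ball satisfies
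\begin{equation}\label{eq:volume}
 \vol B_T(x)\geq\frac{1-\eps}{m}\,\vol B_T(\tilde x).
\end{equation}
Other weakenings of the injectivity radius, by averaged counts of lattice points, appear in work on the Sarnak--Xue density hypothesis \cite{SX,GK}.

\subsection{Growth of almost embedded balls}

Given $o\in M$, we use a probability measure $\nu_R^o$ on $M$, defined in \eqref{eq:nuR}. It is the law of a fixed random walk run from $o$ for $O(R)$ steps, followed by one random jump of length comparable to $R$. Write $\iota>0$ for the discreteness radius of $\Gamma$ at $o$ (Section~\ref{sec:geom}).

\begin{theoremalpha}\label{thm:A}
There are $C_G,c_G>0$, and for each $0<\eps<1$ there are $c_\eps,C_\eps,R_\eps>0$, depending only on $G$ and on $(G,\eps)$ respectively, with the following property. If $R\geq\max\{R_\eps,\log(1/\iota)\}$, then $\nu_R^o(B_{C_GR}(o))\geq1-e^{-R}$, and at least one of the following holds:
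\begin{enumerate}
\item $\vol M\leq e^{C_GR}$.
\item For every $0<T\leq c_\eps R$,
\begin{equation}\label{eq:main1}
 \nu_R^o\bigl\{x:\ B_T(x)\text{ is }(R^{C_\eps T/R},\eps)\text{-embedded}\bigr\}\geq1-\eps.
\end{equation}
Moreover,
\begin{equation}\label{eq:main2}
 \nu_R^o\{x:\ \inj(x)\geq c_G\log R\}\geq1-\eps.
\end{equation}
\end{enumerate}
\end{theoremalpha}

The main assertion is \eqref{eq:main1}. When $T$ is a small multiple of $R/\log R$, the bound on the multiplicity is less than $2$. When $T$ is a small multiple of $R$, it is a small power of $R$. The bound \eqref{eq:main2} comes from the same estimate by a porosity argument.

\subsubsection{Infinite volume}

\begin{corollary}\label{cor:infinite}
For all $\eps,\delta>0$ there is $c=c(G,\eps,\delta)>0$ with the following property. If $\vol M=\infty$, $o\in M$ and $R$ is large enough, then some $x\in B_R(o)$ satisfies:
\begin{enumerate}[label=\textup{(\alph*)}]
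\item $B_{cR/\log R}(x)$ is $(1,\eps)$-embedded;
\item $B_{cR}(x)$ is $(R^\delta,\eps)$-embedded;
\item $\inj(x)\geq c\log R$.
\end{enumerate}
\end{corollary}

By \eqref{eq:volume}, the ball in (a) has at least $1-\eps$ times the volume of a ball of the same radius in $X$. The ball in (b) has exponential volume and loses only a factor of order $R^\delta$.

\subsubsection{Benjamini--Schramm convergence}

\begin{corollary}\label{cor:lattice}
For all $\eps,\delta>0$ there are $c,V_0>0$, depending only on $G,\eps,\delta$, with the following property. If $V_0\leq V=\vol M<\infty$, then properties \textup{(a)--(c)} hold with $R=\log V$ for all $x$ outside a set of volume at most $\eps V$.
\end{corollary}

No congruence hypothesis is made, and $\Gamma$ may have torsion.

\subsubsection{The heat kernel}

The heat kernel at time $t$ spreads over only about $\sqrt t$ scales transversally to its drift, and our method gives the following for it.

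\begin{corollary}\label{cor:heat}
There is $N_0=N_0(G)$ such that the following holds, with constants as in Theorem~\ref{thm:A} after adjustment. Let $t\geq\max\{R_\eps,C_G\log(1/\iota)\}$ be a multiple of $N_0$, and suppose $\vol M>e^{C_Gt}$. Then \eqref{eq:main1} and \eqref{eq:main2} hold with $R=\sqrt t$ and with the heat distribution from $o$ at time $t$ in place of $\nu^o_R$.
\end{corollary}

Averaging over $t$ shows that $\log^{(m)}n$ can be replaced by $\log n$ in \cite[Theorem A]{GMSY}, for every $\eps$.

\subsubsection{Sharpness of the bounds}

Balls in $X$ have exponential volume. By \eqref{eq:volume}, the radius $c\log V$ in Corollary~\ref{cor:lattice} therefore cannot be replaced by $C\log V$ for large $C$. For the same reason the range $T\leq c_\eps R$ in Theorem~\ref{thm:A} is optimal up to the constant. The rank assumption is needed: an infinite regular cover of a compact rank-one manifold, other than the universal cover, has bounded injectivity radius.

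We fall short of the best conceivable statement in two ways. We do not know whether the factor $\log R$ in (a) can be removed. We also do not decide whether the injectivity radius itself must grow faster than $\log R$.

\subsection{Method}

We spread a measure from $o$ along Weyl chambers, so that it becomes almost invariant under a minimal parabolic subgroup $P$. We then study its conditional measures along the opposite unipotent group $U$. A second preimage of a point in a ball gives a second route from $o$, which shows up as extra conditional mass. Suppose that this happens with positive probability at a scale $T=o(R/\log R)$, and fix $w$ slightly larger than $\log R$.

\begin{enumerate}
\item Over a range of about $wT$ scales, the conditional measures acquire $w$ bits of information in the direction of each simple root. This is only about $1/T$ bits per scale.
\item Root subgroups of adjacent simple roots do not commute, so a rectangle with sides in these two directions does not close up. Together with a projection estimate, this produces $cw$ bits within a window of only $2w$ scales. We obtain such windows for all the simple roots at once, on an event of probability $R^{-O(1)}$.
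\item Conditioning on such an event does not destroy almost invariance on windows of length $w$. In the limit, the Nevo--Zimmer theorem leaves two possibilities. One is $G$-invariance, which property~$(T)$ excludes. The other is that some simple root carries no information, which contradicts the second step.
\end{enumerate}
The one logarithm that we lose is the cost of specifying where the windows are.

Several ingredients have precedents. The second step is a finite-scale relative of the high entropy method of Einsiedler and Katok \cite{EK}, which Brown, Rodriguez Hertz and Wang \cite{BRHW} applied to projective factors. The projection estimate is an averaging argument in the style of Kaufman \cite{Kau}. The martingale argument in the third step is a large deviation version of one used by Chaika and Eskin \cite{CE}. Playing boundary theory against property~$(T)$ goes back to Margulis \cite{Mar}. The use of random walk averages, of the inequality of \cite{GLM} and of the Nevo--Zimmer dichotomy for this problem follows \cite{FG,GMSY}. We need only the qualitative form of that dichotomy.

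\subsection{Structure of the paper}

Section~\ref{sec:def} contains the notation and the general form of the main theorem. Section~\ref{sec:main} proves it, assuming three lemmas which correspond to the three steps above. These are established in Sections~\ref{sec:loops}, \ref{sec:crossing} and~\ref{sec:nz}. The corollaries are derived in Section~\ref{sec:consequences}. Appendix~\ref{app} collects some elementary estimates.

\section{Definitions and notation}\label{sec:def}

\subsection{Geometric notation}\label{sec:geom}

Let $r\geq2$ be the real rank of $G$. The letters $c,C$ denote positive constants which may change from line to line. They depend on $G$, and on parameters such as $\eps$ and $c_0$ once these have been fixed.

Give $G$ a left-invariant, right $K$-invariant Riemannian metric inducing the metric of $X$. Write $|g|$ for the distance from $e$ to $g$, and $G_S=\{g:|g|\leq S\}$. Then
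\[
 \|\Ad g\|\leq e^{C|g|},\qquad |g|\leq C+C\log\|\Ad g\|,\qquad |g|\leq d_X(K,gK)+C .
\]
The group $G$ acts on the right on $Y=\Gamma\backslash G$, and $M=Y/K$. The stabiliser of $y=\Gamma g$ is $\Gamma_y=g^{-1}\Gamma g$. We write $\nu*\mu$ for the law of $yg$ when $y\sim\nu$ and $g\sim\mu$ are independent. Recall that bi-$K$-invariant measures on $G$ commute under convolution.

For a fixed small $s_0$, the \emph{discreteness radius} is
\[
 \Ii(y)=\sup\bigl\{s\leq s_0:\ \Gamma_y\cap\exp\{Z\in\g:\|Z\|\leq s\}=\{e\}\bigr\}.
\]
It is positive and $K$-invariant, and $\Ii(yg)\geq e^{-C|g|}\Ii(y)$. We put $\iota=\Ii(o)$. If $S\geq1$ and $\Ii(y)\geq e^{-S}$, then
\begin{equation}\label{eq:packing}
 \#(\Gamma_y\cap G_S)\leq e^{CS},\qquad \|\Ad\sigma-1\|\geq e^{-CS}\quad(e\neq\sigma\in\Gamma_y).
\end{equation}
The first bound follows by packing, and the second holds because $\Ad$ is a closed embedding. We quote two theorems.

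\begin{theorem}[{Gelander--Levit--Margulis \cite[Theorems 1.2 and 1.5]{GLM}}]\label{thm:GLM}
There are a compactly supported bi-$K$-invariant probability $\mu$ on $G$ and constants $\varkappa,b_0>0$, $\theta_0<1$ such that, for all $\Gamma$ and $y$,
\begin{equation}\label{eq:drift}
 \int\Ii(yg)^{-\varkappa}\,d\mu(g)\leq\theta_0\,\Ii(y)^{-\varkappa}+b_0.
\end{equation}
If $\Gamma$ is a lattice, the set $\{\Ii\leq s\}$ has normalised Haar measure at most $Cs^\varkappa$.
\end{theorem}

By concavity we are free to decrease $\varkappa$.

\begin{theorem}[{Nevo--Zimmer \cite[Theorem 1]{NZ}}]\label{thm:NZ}
Let $G$ act continuously on a compact metric space. Let $\nu$ be an ergodic probability which is stationary for an absolutely continuous probability on $G$ whose support generates $G$ as a semigroup. Then $\nu$ is $G$-invariant, or there is a measurable $G$-map to $Q\backslash G$ for a proper parabolic subgroup $Q$.
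\end{theorem}

The map may be taken Borel and strictly equivariant on an invariant conull Borel set \cite[Proposition B.5]{Zim}.

\subsection{Roots and boxes}

Let $A=\exp\mathfrak a$ be a maximal split torus orthogonal to $K$, and $K_0=Z_K(A)$. Let $\Sigma^+$ be the positive restricted roots, $\Delta$ the simple roots, and $\rho$ the half sum of $\Sigma^+$ with multiplicities. Let $U$ and $N$ be the unipotent groups of the positive and of the negative roots. Put $P=K_0AN$ and $P^+=K_0AU$. Haar measure on $U$ or $N$ is denoted by $|\cdot|$.

We identify $\mathfrak a$ with $\RR^\Delta$ through the coordinates $t_\alpha=\alpha(t)$, and order it coordinatewise. The standard basis is $(e_\alpha)$, and $\one=\sum e_\alpha$, $a_t=\exp t$. Define $\hh:G\to\mathfrak a$ by $g\in Ua_{\hh(g)}K$. This is a $1$-Lipschitz function on $X$, and
\begin{equation}\label{eq:iwasawa}
 \hh(qg)=\hh(q)+\hh(g)\quad(q\in P^+),\qquad \rho(\hh(n))\leq0\quad(n\in N);
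\end{equation}
see \cite[Chapter IV, \S6]{Hel} for the inequality.

For $u\in U$ write $\log u=\sum_{\chi\in\Sigma^+}X_\chi(u)$ with $X_\chi(u)\in\g_\chi$. The \emph{boxes} are
\[
 B(t)=\{u\in U:\ \|X_\chi(u)\|\leq e^{\chi(t)}\text{ for all }\chi\}=a_tB(0)a_t^{-1}.
\]
They are symmetric and increase with $t$. By the Campbell--Hausdorff formula,
\begin{equation}\label{eq:BCH}
 B(t)\,B(t-s\one)\subseteq B(t+Ce^{-s}\one)\qquad(s\geq0).
\end{equation}

For $\alpha\in\Delta$ let $U_\alpha=\exp(\g_\alpha\oplus\g_{2\alpha})$, where $\g_{2\alpha}$ may be zero, and put
\[
 |u|_\alpha=\max\{\|X_\alpha(u)\|,\|X_{2\alpha}(u)\|^{1/2}\}.
\]
This depends only on the image of $u$ under the natural homomorphism $U\to U_\alpha$, and $|a_tua_t^{-1}|_\alpha=e^{t_\alpha}|u|_\alpha$. A root \emph{involves} $\alpha$ if its $\alpha$-coefficient is nonzero. Let $Q_\alpha\supset P$ be the maximal parabolic whose Levi factor has simple roots $\Delta\setminus\{\alpha\}$. Thus $u\in U$ lies in $Q_\alpha$ exactly when $X_\chi(u)=0$ for all $\chi$ involving $\alpha$.

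\subsection{Statement of the main theorem}

Fix the bi-$K$-invariant probability density $\psi(g)=c\exp(-\Lambda\,d_X(K,gK))$. The constant $\Lambda$ is taken large enough that $\psi$ has the finitely many exponential moments used below. For any probability $\nu$ on $Y$, the measure $\nu*\psi$ has a positive density $\varphi$ with
\begin{equation}\label{eq:loglip}
 \varphi(yg)\leq e^{\Lambda|g|}\varphi(y).
\end{equation}

\begin{definition}\label{def:average}
Let $R\leq L$. Let $\nu_0$ be a $K$-invariant probability on $Y$ supported over $B_L(o)$, and let $\Qq\subseteq[R,L]^\Delta$ be a cube of side $R$. Let $\varphi$ be the density of $\nu_0*\psi$, and put
\[
 f_t(y)=R^{-r}\int_{\Qq+t}\varphi(ya_s^{-1})\,ds,\qquad f=f_0.
\]
We call $f$ an \emph{admissible average with parameters $(R,L)$} if $\int\Ii^{-\varkappa}f\leq R$.
\end{definition}

We identify densities with measures. If $y$ has law $f$, then $ya_t$ has law $f_t$.

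\begin{theorem}[Almost embedded balls vs controlled volume]\label{thm:main}
There are $C_G,c_G>0$, and for each $\eps$ there are $c_\eps,C_\eps,R_\eps>0$, with the following property. Let $f$ be an admissible average with parameters $(R,L)$, where $R\geq R_\eps$, and suppose $\vol M\geq e^{C_GL}$. Then the projection of $f$ to $M$ satisfies \eqref{eq:main1} for every $0<T\leq c_\eps R$, and satisfies \eqref{eq:main2}.
\end{theorem}

\section{Conditional measures and the proof of the main theorem}\label{sec:main}

We argue along a sequence of groups $\Gamma$ and admissible averages with $R\to\infty$ and $\vol M\geq e^{C_GL}$. The constant $C_G$ is chosen in Lemma~\ref{lem:limit}. Limits, the symbol $o(\cdot)$ and the word ``eventually'' refer to this sequence, and we pass to subsequences freely.

\subsection{Preliminaries on admissible averages}

\begin{lemma}\label{lem:F}
Let $\|t\|_\infty\leq R/2$.
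\begin{enumerate}[label=\textup{(F\arabic*)}]
\item For $p$ in a compact subset of $P$, $f_t(yp)\leq Cf_t(y)$. Hence, if $N_0$ is a compact neighbourhood of $e$ in a connected subgroup of $N$ and $\Phi\geq0$, then
\[
 \int\Phi f_t\leq C\int\Bigl(\int_{N_0}\Phi(yn)\,dn\Bigr)f_t(y)\,dy .
\]
\item $\|f_t-f\|_1\leq C\|t\|/R$. In particular $f_t\{\Ii\leq e^{-\sqrt R}\}\to0$ if $t=o(R)$.
\item If $S=o(R)$, then outside a set of $f_t$-measure $o(1)$ we have $f_t(yp)\geq cf_t(y)$ for all $p\in P\cap G_S$.
\item The projections of $f_t$ and $f_t*\psi$ to $M$ give mass at least $1-e^{-L}$ to $B_{CL}(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $s\in\Qq+t$ satisfies $s\geq(R/2)\one$, so conjugation by $a_s$ contracts $N$ by a factor of at least $e^{R/2}$. Together with \eqref{eq:loglip} this gives (F1). Property (F2) holds because the cube is almost invariant, and by Markov's inequality. Property (F4) follows from the exponential moment of $\psi$.

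For (F3) write $p=k_0a_{s'}n$, so that $\|s'\|\leq CS$ and $\|\log n\|\leq e^{CS}$. Then $ypa_s^{-1}=ya_{s-s'}^{-1}\cdot k_0\,a_sna_s^{-1}$, and the last two factors are bounded. So $f_t(yp)\geq cf^\circ(y)$, where $f^\circ\leq f_t$ is obtained by integrating only over points at distance at least $CS$ from the boundary of the cube. Since $\|f_t-f^\circ\|_1\to0$, we have $f^\circ\geq f_t/2$ outside a set of $f_t$-measure $o(1)$.
\end{proof}

The quantity that we estimate is
\[
 D_{T,c_0}(y)=\#\{\sigma\in\Gamma_y\setminus\{e\}:\ |\sigma|\leq T,\ 2\rho(\hh(\sigma))\geq-c_0\}.
\]
It counts nearby orbit points which are at least about as close as the given one to a certain point at infinity.

\begin{proposition}\label{prop:few}
Fix $c_0>0$. Let $T\geq\sqrt R$ and $I\geq1$ satisfy
\[
 T=o(R),\qquad T\log R=o\bigl(R\log(1+I)\bigr).
\]
Then $f\{D_{T,c_0}\geq I\}\to0$.
\end{proposition}

For its proof we fix integers $w$ with
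\begin{equation}\label{eq:w}
 \log R=o(w),\qquad w\leq(\log R)^2,\qquad Tw=o\bigl(R\log(1+I)\bigr).
\end{equation}
A \emph{position} is a point $t\in\ZZ^\Delta$ with $\|t\|_\infty\leq R/4$.

The conditional measure of $f$ along $U$ is $\lambda_y(\mathcal A)=\int_{\mathcal A}f(yv)\,dv$. To work with it by elementary means, we cut the $U$-orbits into large boxes. Let
\[
 \Omega=Y\times B(R\one),\qquad d\PP(y_0,u)=\frac{f(y_0u)\,dy_0\,du}{|B(R\one)|}.
\]
To $\omega=(y_0,u)$ we attach the point $y=y_0u$. It has law $f$, while $u$ is uniform and independent of $y$. Two points $(y_0,u)$ and $(y_0,u')$ with the same first coordinate are \emph{related}, with \emph{displacement} $u^{-1}u'$. For $S\subseteq\Omega$ put
\[
 \lambda_\omega(S;\mathcal A)=\lambda_y\{v\in\mathcal A:\ (y_0,uv)\in S\}.
\]
Subsets of $Y$ are regarded as subsets of $\Omega$ through $\omega\mapsto y$. All sets that we construct are Borel or analytic up to null sets.

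\begin{lemma}\label{lem:cover}
Fix $b\geq0$. For $S\subseteq\Omega$, $\eta>0$ and $t\leq(R/2)\one$,
\[
 \PP\{\omega\in S:\ \lambda_\omega(S;B(t-b\one))\leq\eta\,\lambda_y(B(t))\}\leq C(\eta+e^{-R/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:BCH}, $uB(t)\subseteq B(R\one)$ except with probability $Ce^{-R/2}$. Fix $y_0$. Among the remaining points of the set in question, choose a maximal family $u_i$ with $u_j\notin u_iB(t-b\one)$ for $i\neq j$. The sets $u_iB(t-b\one)$ cover these points. The sets $u_iB(t)$ have overlap bounded in terms of $b$, as one sees by conjugating to $t=0$. Sum the defining inequality over $i$ and integrate over $y_0$.
\end{proof}

\begin{definition}
A set $F\subseteq\Omega$ is \emph{$(\alpha,t,s)$-flat} if, whenever two related points of $F$ have displacement $v\in B(t+\one)$, we have $|v|_\alpha\leq e^{t_\alpha-s}$.
\end{definition}

Informally, a flat set carries no information in the direction $\alpha$ at the $s$ scales below $t_\alpha$. We express the presence of information by saying that all flat subsets are small.

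\subsection{Statements of the key lemmas}

Let $H$ be the largest height of a root, and put $H_0=2H+5$. The constant $c_1>0$ below comes from Lemma~\ref{lem:proj}.

\begin{lemma}[Loops give information]\label{lem:seeds}
In the setting of Proposition~\ref{prop:few}, suppose $f\{D_{T,c_0}\geq I\}\geq\eps>0$. Then eventually there are a position $t^0=o(R)$, integers $\ell\geq\sqrt R$ and $d_\alpha,d_\alpha'=o(R)$ with
\[
 H_0\ell\leq d_\alpha\leq d_\alpha'-H_0\ell\qquad(\alpha\in\Delta),
\]
and a set $E_0\subseteq\Omega$ with $\PP(E_0)\geq1/R$, having the following property. For $\alpha\in\Delta$ and $d\in\{d_\alpha,d_\alpha'\}$, every $(\alpha,t^0+de_\alpha,2\ell)$-flat subset of $E_0$ has probability at most $e^{-c_1w}$.
\end{lemma}

\begin{lemma}[Concentration in a short window]\label{lem:crossing}
With these data, let $\alpha\in\Delta$, and let $E\subseteq E_0$ satisfy $\PP(E)\geq R^{-C}$. Then eventually there are $E'\subseteq E$ with $\PP(E')\geq\PP(E)/2R$ and a position $\tau=o(R)$ with
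\[
 \tau_\alpha\geq t^0_\alpha+d'_\alpha-2\ell,\qquad \tau_\beta\leq t^0_\beta+d_\beta+\ell\quad(\beta\neq\alpha),
\]
such that every $(\alpha,\tau,2w)$-flat subset of $E'$ has probability less than $e^{-c_1w/2}$.
\end{lemma}

\begin{lemma}[Some direction is flat]\label{lem:flat}
Let $\tau^\alpha=o(R)$, $\alpha\in\Delta$, be positions such that $(\tau^\alpha_\alpha-\tau^\beta_\alpha)/w\to\infty$ whenever $\alpha\neq\beta$. Let $E\subseteq\Omega$ satisfy $\log(1/\PP(E))=o(w)$, and fix $\kappa>0$. Then, along a subsequence, $E$ has for some $\alpha$ an $(\alpha,\tau^\alpha,2w)$-flat subset of probability at least $e^{-\kappa w}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
If the proposition fails, Lemma~\ref{lem:seeds} applies along a subsequence. Starting from $E_0$, apply Lemma~\ref{lem:crossing} once for each simple root, each time to the set produced before. We obtain a set $E$ with $\PP(E)\geq R^{-1}(2R)^{-r}$ and positions $\tau^\alpha$. For every $\alpha$, all $(\alpha,\tau^\alpha,2w)$-flat subsets of $E$ have probability less than $e^{-c_1w/2}$. For $\beta\neq\alpha$ we have $\tau^\alpha_\alpha-\tau^\beta_\alpha\geq(H_0-3)\ell\geq\sqrt R$. By \eqref{eq:w}, this contradicts Lemma~\ref{lem:flat} with $\kappa=c_1/2$.
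\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of \eqref{eq:main1}]
Suppose that no constants work for some $\eps$. Then there is a sequence, indexed by $i$, with $R\to\infty$ and $T\leq R/i$, for which $B_T(x)$ fails to be $(R^{iT/R},\eps)$-embedded with probability greater than $\eps$. Put $I=\lfloor R^{iT/R}\rfloor\geq1$. Then $\log(1+I)\geq i\,(T/R)\log R$.

Let $y=\Gamma g$ lie over such an $x$. Write the points of $B_T(gK)$ as $z=gka_tK$, with $k\in K$ and $t\geq0$. For a uniformly chosen $z$, the element $k$ may be taken uniform. By Lemma~\ref{lem:shell} there is $c_0=c_0(\eps)$ such that
\begin{equation}\label{eq:shell}
 2\rho(t)\geq2\|\rho\|T-c_0
\end{equation}
outside an $\eps/2$-fraction of the ball. If $z$ has multiplicity greater than $I$, there are at least $I$ nontrivial $\sigma\in\Gamma_{yk}$ with $d_X(a_tK,\sigma K)<T$. Each satisfies $|\sigma|\leq2T+C$ and $\|t-\hh(\sigma)\|<T$. Under \eqref{eq:shell} it follows that $2\rho(\hh(\sigma))\geq-c_0$. Therefore, for independent $y\sim f$ and uniform $k$, we have $D_{2T+C,c_0}(yk)\geq I$ with probability at least $\eps^2/2$.

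Outside a subset of $K$ of measure $\eps^2/4$, we can write $k=nq$ with $n\in N$ and $q\in P^+$ in fixed compact sets. If $\sigma\in\Gamma_{yk}$, then $q\sigma q^{-1}\in\Gamma_{yn}$, and $\hh(q\sigma q^{-1})=\hh(\sigma)+O(1)$ by \eqref{eq:iwasawa}. By (F1) the law of $yn$ is at most $Cf$. Hence
\[
 f\{D_{T',c_0+C}\geq I\}\geq c,\qquad T'=\max\{2T+C,\sqrt R\}.
\]
The pair $(T',I)$ satisfies the hypotheses of Proposition~\ref{prop:few}, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main2}]
Put $T=\sqrt R$ and $s=c_G\log R$. We show that $f\{\inj\leq s\}\to0$ along every sequence, if $c_G$ is small in terms of $G$.

Let $N(0)\subset N$ be the box defined like $B(0)$. Put $a(\tau)=a_{\tau\one}$ and $N(\tau)=a(\tau)N(0)a(\tau)^{-1}$. These symmetric sets shrink as $\tau$ grows, their measure is exponential in $\tau$, and $N(\tau)^2\subseteq N(\tau-C)$. For a constant $c_0=c_0(G)$ fixed below, let
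\[
 Z_y=\{n\in N(0):\ D_{T,c_0}(yn)=0\}.
\]
By Proposition~\ref{prop:few} with $I=1$, and by (F1), the $f$-average of $|N(0)\setminus Z_y|$ tends to zero.

\begin{claim}
There is $C_2=C_2(G)$ with the following property. If $n\in N(0)$, $C_2s\leq\tau\leq T/C_2$ and $\inj(yna(\tau))\leq s$, then $nN(\tau-C_2s)$ contains a set $n_0N(\tau+C_2s)$ disjoint from $Z_y$.
\end{claim}

To prove the claim, take $e\neq\sigma\in\Gamma_{yna(\tau)}$ with $|\sigma|\leq2s+C$. Lemma~\ref{lem:poly}(i), applied to $\sigma^{-1}$, gives $\sigma n_1=n_2q$ with $n_1,n_2\in N$ and $q\in P^+$ all of length at most $Cs$. Replacing $(\sigma,n_1,n_2,q)$ by $(\sigma^{-1},n_2,n_1,q^{-1})$ if necessary, we may assume that $\rho(\hh(q))\leq0$.

Let $n_3\in N(C_2s)$. For large $C_2$, the element $qn_3q^{-1}$ is close to $e$, so it equals $n_4q_4$ with $n_4\in N$ and $q_4\in P^+$ bounded. Thus $\sigma n_1n_3=n_2n_4\cdot q_4q$. Put
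\[
 n'=na(\tau)n_1n_3a(\tau)^{-1},\qquad n''=na(\tau)n_2n_4a(\tau)^{-1},\qquad q'=a(\tau)q_4qa(\tau)^{-1}.
\]
Then $n',n''\in nN(\tau-C_2s)\subseteq N(0)^2$. The conjugate $\tilde\sigma=na(\tau)\sigma a(\tau)^{-1}n^{-1}\in\Gamma_y$ satisfies $\tilde\sigma n'=n''q'$. Hence
\[
 \sigma':=n'^{-1}\tilde\sigma^{-1}n'=q'^{-1}n''^{-1}n'
\]
is a nontrivial element of $\Gamma_{yn'}$. It has $|\sigma'|\leq C(\tau+s)\leq T$, and $\hh(\sigma')=-\hh(q)+O(1)$ by \eqref{eq:iwasawa}. So $D_{T,c_0}(yn')\geq1$ for a suitable $c_0(G)$. As $n_3$ varies, $n'$ runs over a set of the required form. This proves the claim.

Fix $y$. For $n'\in N(0)^2$ let $i(n')$ be the supremum of the integers $i$ such that $n'N(i)$ meets $Z_y$. For integers $\tau$ in the range of the claim, put
\[
 W_\tau=\{n'\in N(0)^2:\ |i(n')-\tau|\leq3C_2s\},\qquad
 A_\tau=\{n\in Z_y:\ \inj(yna(\tau))\leq s\}.
\]
Clearly $\sum_\tau|W_\tau|\leq Cs$. If $n\in A_\tau$, the claim gives $n_0N(\tau+C_2s+C)\subseteq W_\tau$. So $W_\tau$ occupies a proportion at least $e^{-Cs}$ of $nN(\tau-C_2s)$. By Fubini's theorem, $|A_\tau|\leq e^{Cs}|W_\tau|$, and therefore $\sum_\tau|A_\tau|\leq e^{Cs}$.

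Now choose $y\sim f$, and $n$ and $\tau$ uniformly. The probability that $\inj(yna(\tau))\leq s$ is at most $o(1)+Ce^{Cs}/T$, which tends to zero for small $c_G$. By (F1), the law of $yna(\tau)$ given $n,\tau$ is at least $cf_{\tau\one}$. By (F2), $\|f_{\tau\one}-f\|_1\to0$. The assertion follows.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{thm:A}]
Let $\delta_o$ be the $K$-invariant probability on the fibre of $Y$ over $o$. For a cube $\Qq$, let $\mu_\Qq$ be the law of $ka_sk'$, with $k,k'\in K$ and $s\in\Qq$ uniform. Take $\Qq=[R,2R]^\Delta$ and $j=\lceil C_3R\rceil$, and define
\begin{equation}\label{eq:nuR}
 \nu_R^o=\text{the projection to $M$ of }\ \delta_o*\mu^{*j}*\psi*\mu_\Qq .
\end{equation}
This is the projection of the average $f$ built from $\nu_0=\delta_o*\mu^{*j}$ and $\Qq$, with $L=CR$. Commuting $\mu^{*j}$ to the end and iterating \eqref{eq:drift} gives
\[
 \int\Ii^{-\varkappa}f\leq\theta_0^{\,j}e^{CR}\iota^{-\varkappa}+\frac{b_0}{1-\theta_0}.
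\]
This is bounded when $\iota\geq e^{-R}$ and $C_3=C_3(G)$ is large. So $f$ is admissible for large $R$. Theorem~\ref{thm:A} now follows from Theorem~\ref{thm:main} and (F4).
\end{proof}

\section{From loops to information}\label{sec:loops}

\subsection{A projection estimate}

Flatness controls only the $U_\alpha$-component of a displacement. We first show that, off a small set, it controls all the coordinates involving $\alpha$. The reason is that $f$ is smooth along $N$, and $N$ puts the projection to $\g_\alpha$ in general position.

\begin{lemma}\label{lem:proj}
There is $0<c_1<1/2$ such that eventually the following holds. Every $(\alpha,t,s+w)$-flat set $F$ has a subset $F^\flat$ with $\PP(F\setminus F^\flat)\leq e^{-2c_1w}$ and the following property. If $t'\leq t$ is a position with $t'_\alpha\geq t_\alpha-s$, then every displacement between points of $F^\flat$ which lies in $B(t')$ lies in $B(t'-e_\alpha)$.
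\end{lemma}

\begin{proof}
There are at most $R^r$ positions, and $\log R=o(w)$. So it suffices to treat one $t'$ at the cost of removing a set of probability $Ce^{-cw}$. After conjugating by $a_{t'}$ and replacing $f$ by $f_{t'}$, we may suppose $t'=0$. Displacements within $F$ that lie in $B(\one)$ then satisfy $\|X_\alpha\|\leq e^{-w}$.

Let $\xi$ and $\pr$ be as in Lemma~\ref{lem:poly}(ii). The closure of $B(0)\setminus B(-e_\alpha)$ does not meet $Q_\alpha$. So there are $b,c_2>0$ such that every $v\in(B(0)\setminus B(-e_\alpha))B(-b\one)$ lies in $B(\one)$ and has $\dist(v\xi,\RR\xi)\geq c_2$. Put
\[
 \mathcal N=\{v\in B(\one):\ \dist(v\xi,\RR\xi)\geq c_2,\ \|X_\alpha(v)\|\leq e^{-w}\},\qquad
 \Phi(y)=\frac{\lambda_y(\mathcal N)}{\lambda_y(B(3\one))}.
\]
We claim that $\int\Phi f\leq Ce^{-c_3w}$ for some $c_3>0$.

Take a small neighbourhood $N_0$ of $e$ in $N$. For $n\in N_0$ and $v\in B(3\one)$ we can write $nv=(n\cdot v)p$, with $n\cdot v\in U$ and $p$ in a fixed compact subset of $P$. The maps $v\mapsto n\cdot v$ have Jacobians comparable to $1$, and we may assume $n\cdot B(\one)\subseteq B(2\one)\subseteq n\cdot B(3\one)$. By (F1), $\lambda_{yn}(\mathcal A)$ is comparable to $\lambda_y(n\cdot\mathcal A)$ for $\mathcal A\subseteq B(3\one)$. Hence
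\[
 \Phi(yn)\leq C\,\frac{\lambda_y(n\cdot\mathcal N)}{\lambda_y(B(2\one))}.
\]
If $v'=n\cdot v$ with $v\in\mathcal N$, then $n^{-1}v'\xi$ is a multiple of $v\xi$ by a scalar of modulus comparable to $1$. Since $n$ fixes $\xi$, we get
\[
 \dist(v'\xi,\RR\xi)\geq c,\qquad\|\pr(n^{-1}v'\xi)\|\leq Ce^{-w}.
\]
For fixed $v'$, Lemma~\ref{lem:poly}(ii) confines such $n$ to a set of measure $Ce^{-c_3w}$. Thus $\int_{N_0}\Phi(yn)\,dn\leq Ce^{-c_3w}$, and (F1) gives the claim.

Put $\eta=e^{-c_3w/2}$, and choose $b'$ with $B(0)B(3\one)\subseteq B(b'\one)$. Remove from $F$ the points with $\Phi(y)>\eta$, and those with $\lambda_\omega(F;B(-b\one))\leq\eta\lambda_y(B(b'\one))$. By the claim and Lemma~\ref{lem:cover}, this costs at most $C\eta$.

Suppose two remaining points $\omega,\omega'$ have displacement in $B(0)\setminus B(-e_\alpha)$. Every point of $F$ whose displacement from $\omega'$ lies in $B(-b\one)$ has its displacement from $\omega$ in $\mathcal N$. So
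\[
 \lambda_y(\mathcal N)\geq\lambda_{\omega'}(F;B(-b\one))>\eta\,\lambda_{y'}(B(b'\one))\geq\eta\,\lambda_y(B(3\one)),
\]
which contradicts $\Phi(y)\leq\eta$.
\end{proof}

\subsection{A loop increases the conditional mass}

\begin{lemma}\label{lem:rich}
Under the hypotheses of Lemma~\ref{lem:seeds}, there are $0<c\leq1$ and an integer $T_2$ with $T\leq T_2\leq CT$ having the following property. Call $t$ \emph{rich for $y$} if
\[
 \lambda_y(B(t))\geq(1+cI)\,\lambda_y(B(t-T_2e_\alpha))\qquad\text{for all }\alpha\in\Delta.
\]
Then every position $t=o(R)$ is eventually rich with probability at least $\eps/2$.
\end{lemma}

\begin{proof}
We will choose integers $T_1,T_2$, in this order, as large multiples of $T$ up to rounding. Let $t^+=(T_1+b)\one$, where the integer constant $b$ is such that $B(t^+-\one)B(T_1\one)\subseteq B(t^+)$ and $B(0)^2\subseteq B(b\one)$. Conjugating by $a_{t-t^+}$ replaces $f$ by $f_{t-t^+}$, to which Lemma~\ref{lem:F} applies equally. So we treat $t=t^+$, and keep the notation $f$. Let $S$ be the set of $y$ with $D_{T,c_0}(y)\geq I$ for which:
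\begin{enumerate}[label=(\alph*)]
\item every $\sigma\in\Gamma_y\cap G_T$ factors as $up^{-1}$, with $u\in B(T_1\one)$ and $p\in P\cap G_{T_1}$;
\item $f(yp)\geq cf(y)$ for all $p\in P\cap G_{T_1}$;
\item for every $\alpha$, the set $B(t^++b\one-T_2e_\alpha)\,(P\cap G_{2T_1})$ contains no nontrivial element of $\Gamma_y$.
\end{enumerate}

\emph{Step 1: each of \textup{(a)--(c)} holds with probability $1-o(1)$.}
For (b) this is (F3). For (a), by (F1) and (F2) it suffices to fix $y$ with $\Ii(y)\geq e^{-T}$ and to prove (a) at $yn$ for most $n\in N_0$. We have $\Gamma_{yn}=n^{-1}\Gamma_yn$. By \eqref{eq:packing}, at most $e^{CT}$ elements of $\Gamma_y$ are relevant. Apply Lemma~\ref{lem:poly}(i) to each of them, with $S'$ a large multiple of $T$, and take a union bound. This fixes $T_1$.

For (c), put $a=a_{T_2e_\alpha}$ and suppose that $e\neq\sigma\in\Gamma_y$ lies in the set in question. Conjugation by $a$ maps $B(t^++b\one-T_2e_\alpha)$ onto $B(t^++b\one)$, and does not expand $N$. So both $\sigma$ and $\sigma'=a\sigma a^{-1}$ have length at most $C_4T$, with $C_4$ independent of $T_2$. In other words, the stabiliser of $y'=ya^{-1}$ contains some $\sigma'\neq e$ with $\sigma',a^{-1}\sigma'a\in G_{C_4T}$. The point $y'$ has law $f_{-T_2e_\alpha}$. Randomise it by $N_0$ as before, and use \eqref{eq:packing} and Lemma~\ref{lem:poly}(iii). The probability is at most $o(1)+e^{CT-cT_2}$, with $c,C$ independent of $T_2$. This fixes $T_2$.

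By (F2), it follows that $f(S)\geq\eps-o(1)$.

\emph{Step 2: the extra mass.}
Fix $\alpha$ and $y=\Gamma g$. Put $t^-=t^+-T_2e_\alpha$ and $B^-=B(t^--\one)$. For $\gamma\in\Gamma$, let $\mathcal A_\gamma$ be the set of $v\in B^-$ such that $yv\in S$ and $\sigma=(gv)^{-1}\gamma(gv)$ is counted by $D_{T,c_0}(yv)$. For such $v$, write $\sigma=up^{-1}$ as in (a), and put $\phi_\gamma(v)=vu$. Then
\begin{equation}\label{eq:partner}
 \gamma\,gvp=g\,\phi_\gamma(v).
\end{equation}
We have $\phi_\gamma(v)\in B(t^+)$. Also $\phi_\gamma(v)\notin B(t^-)$, since otherwise $u\in B(t^-+b\one)$ and $\sigma$ violates (c) at $yv$.

The map $(\gamma,v)\mapsto\phi_\gamma(v)$ is injective. Indeed, if $(\gamma_1,v_1)$ and $(\gamma_2,v_2)$ have the same image, then \eqref{eq:partner} gives
\[
 (gv_1)^{-1}\gamma_2^{-1}\gamma_1(gv_1)=v_1^{-1}v_2\,p_2p_1^{-1}.
\]
By (c) at $yv_1$, this element is trivial. So $\gamma_1=\gamma_2$, and $v_1=v_2$ because $U\cap P=\{e\}$.

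The map $\phi_\gamma$ is a restriction of the action of $g^{-1}\gamma g$ on $G/P$, read in the chart $U$. Its Jacobian at $v$ is the absolute determinant of $\Ad(p^{-1})$ on $\g/\operatorname{Lie}P$. If $p^{-1}=k_0a_sn$, this equals $e^{2\rho(s)}$. By \eqref{eq:iwasawa}, $\hh(\sigma)=s+\hh(n)$, and so $2\rho(s)\geq2\rho(\hh(\sigma))\geq-c_0$. Moreover $f(y\phi_\gamma(v))=f(yvp)\geq cf(yv)$ by \eqref{eq:partner} and (b). Thus $\lambda_y(\phi_\gamma(\mathcal A_\gamma))\geq c\lambda_y(\mathcal A_\gamma)$. Summing over $\gamma$ gives
\[
 \lambda_y(B(t^+))-\lambda_y(B(t^-))\geq cI\,\lambda_y\{v\in B^-:\ yv\in S\}.
\]
By Lemma~\ref{lem:cover}, the last measure exceeds $\eta\lambda_y(B(t^-))$ for all $y\in S$ outside a set of probability $C\eta+o(1)$. Take $\eta=\eps/(4rC)$ and use a union bound over $\alpha$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:seeds}}

Let $c,T_2$ be as in Lemma~\ref{lem:rich}. Put $\eta=\eps/(8r)$, and fix an integer $J_0>(4H_0+4)/\eta$. Set
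\[
 J=\Bigl\lceil\frac{2w}{c\eta\log(1+I)}\Bigr\rceil,\qquad\ell=JT_2 .
\]
Then $(1+cI)^{\eta J/2}\geq e^w$ and $\ell\geq\sqrt R$. Also $\ell=o(R)$, by \eqref{eq:w} and $T=o(R)$.

Consider the grid $T_2\{1,\dots,J_0J\}^\Delta$. With probability at least $\eps/4$, a proportion at least $\eps/4$ of its points are rich. Fix such a $y$. Call a rich grid point $t$ \emph{$\alpha$-poor} if fewer than $\eta J_0J$ of the grid points $t+iT_2e_\alpha$, $i\geq1$, are rich. Each grid line parallel to $e_\alpha$ contains at most $\eta J_0J+1$ such points. Since $r(\eta+1/J_0)<\eps/4$, some rich point $t^0$ is not $\alpha$-poor for any $\alpha$.

Fix $\alpha$, and split the range $1\leq i\leq J_0J$ into $J_0$ intervals of length $J$. At least $\eta J_0/2\geq2H_0+2$ of them contain at least $\eta J/2$ indices $i$ for which $t^0+iT_2e_\alpha$ is rich. If the $k$-th interval is one of these and $d=k\ell$, multiplying the inequalities of Lemma~\ref{lem:rich} gives
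\begin{equation}\label{eq:info}
 \lambda_y\bigl(B(t^0+(d-\ell)e_\alpha)\bigr)\leq e^{-w}\lambda_y\bigl(B(t^0+de_\alpha)\bigr).
\end{equation}
So we can choose two values $d_\alpha,d'_\alpha$ of $d$ which satisfy \eqref{eq:info} and are spaced as required. There are at most $(J_0J)^rJ_0^{2r}\leq C(\log R)^{2r}$ possibilities for $t^0$ and all the $d_\alpha,d_\alpha'$. One of them occurs on a set $E_0$ of probability at least $1/R$.

Let $F\subseteq E_0$ be $(\alpha,t,2\ell)$-flat, where $t=t^0+de_\alpha$ and $d\in\{d_\alpha,d'_\alpha\}$. Since $w\leq\ell$, Lemma~\ref{lem:proj} applies with $s=\ell$. Using it at $t,t-e_\alpha,\dots$ in turn, we see that every displacement within $F^\flat$ which lies in $B(t)$ lies in $B(t-\ell e_\alpha)$. By \eqref{eq:info}, $\lambda_\omega(F^\flat;B(t))\leq e^{-w}\lambda_y(B(t))$ for all $\omega\in F^\flat$. Lemma~\ref{lem:cover} gives $\PP(F^\flat)\leq Ce^{-w}$. Hence $\PP(F)\leq e^{-c_1w}$ eventually. \qed

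\section{Crossing adjacent roots}\label{sec:crossing}

We prove Lemma~\ref{lem:crossing}. Since $G$ is simple and $r\geq2$, there is a simple root $\beta$ with $\langle\alpha,\beta\rangle<0$.

\begin{lemma}[Rectangles do not close]\label{lem:rectangle}
If $v,v'\in U_\alpha\setminus\{e\}$ and $z\in U_\beta\setminus\{e\}$, then $v^{-1}zv'\notin Q_\alpha$.
\end{lemma}

\begin{proof}
The positive roots involving $\alpha$ define a normal subgroup of $U$ which contains $U_\alpha$ and meets $Q_\alpha$ trivially. It contains $v^{-1}zv'z^{-1}$, and $z\in Q_\alpha$. So if $v^{-1}zv'\in Q_\alpha$, then $zv'z^{-1}=v\in U_\alpha$.

Let $\chi\in\{\alpha,2\alpha\}$ be the lowest root with $X_\chi(v')\neq0$, and $\chi'\in\{\beta,2\beta\}$ the lowest with $X_{\chi'}(z)\neq0$. The $(\chi+\chi')$-component of $\Ad(z)\log v'$ is $[X_{\chi'}(z),X_\chi(v')]$. This is nonzero. Indeed, $X_\chi(v')$ is the raising element of an $\mathfrak{sl}_2$-triple for which $\g_{\chi'}$ has negative weight, because $\langle\chi,\chi'\rangle<0$. Thus $zv'z^{-1}\notin U_\alpha$.
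\end{proof}

Put $t^{\mathrm c}=t^0+d'_\alpha e_\alpha$ and $t^{\mathrm r}=t^0+d_\beta e_\beta$. For integers $j\in(t^{\mathrm c}_\alpha-2\ell,t^{\mathrm c}_\alpha+1]$ and $l\in(t^{\mathrm r}_\beta-2\ell,t^{\mathrm r}_\beta+1]$, define the \emph{column moves} and the \emph{row moves}
\[
 \mathcal C_j=\{v\in B(t^{\mathrm c}+\one):e^{j-1}<|v|_\alpha\leq e^j\},\qquad
 \mathcal R_l=\{z\in B(t^{\mathrm r}+\one):e^{l-1}<|z|_\beta\leq e^l\}.
\]
A set with no displacement in any $\mathcal C_j$ is $(\alpha,t^{\mathrm c},2\ell)$-flat. A set with no displacement in any $\mathcal R_l$ is $(\beta,t^{\mathrm r},2\ell)$-flat. By Lemma~\ref{lem:seeds}, a subset of $E_0$ of either kind has probability at most $e^{-c_1w}$.

Let $t(j,l)$ be the position with $\alpha$-coordinate $j$, with $\beta$-coordinate $l$, and with $\alpha'$-coordinate $t^0_{\alpha'}+d_{\alpha'}$ for every other simple root $\alpha'$. Fix an integer $b$ with $B(0)^3\subseteq B(b\one)$.

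\begin{claim}\label{cl:rectangle}
Eventually, for all $j,l$, all $v,v'\in\mathcal C_j$ and all $z\in\mathcal R_l$,
\[
 v^{-1}zv'\in B(t(j,l)+b\one)\setminus B(t(j,l)+b\one-we_\alpha).
\]
\end{claim}

\begin{proof}
Each coordinate of $t(j,l)-t^0$ is at least $(H_0-2)\ell$. So for every positive root $\chi$ not proportional to $\alpha$,
\[
 \chi(t(j,l))-\chi(t^{\mathrm c}+\one)\geq-H(2\ell+1)+(H_0-2)\ell-1\geq\ell .
\]
The same holds with $\beta,t^{\mathrm r}$ in place of $\alpha,t^{\mathrm c}$. Conjugate by $a_{t(j,l)}^{-1}$. Then $v,v',z$ become elements of $B(0)$, which gives the inclusion. Moreover $v$ and $v'$ come within $o(1)$ of the compact set $\{u\in U_\alpha:e^{-1}\leq|u|_\alpha\leq1\}$, and $z$ comes within $o(1)$ of the corresponding subset of $U_\beta$. Suppose the product lay in $B(b\one-we_\alpha)$ along a subsequence. Since $w\to\infty$, its limit points would lie in $Q_\alpha$, contrary to Lemma~\ref{lem:rectangle}.
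\end{proof}

Let $\tau(j)$ have $\alpha$-coordinate $j+b$, and $\alpha'$-coordinate $t^0_{\alpha'}+d_{\alpha'}+b+1$ for all $\alpha'\neq\alpha$. This position satisfies the bounds required in Lemma~\ref{lem:crossing}, and $t(j,l)+b\one\leq\tau(j)$. For an $(\alpha,\tau(j),2w)$-flat set $F$, let $F^\flat$ be given by Lemma~\ref{lem:proj} with $s=w$. Let $F^\sharp$ be the set of $\omega\in E_0$ which are related to some point of $F^\flat$ with displacement in $\mathcal C_j$.

\begin{claim}\label{cl:sharp}
$\PP(F^\sharp)\leq e^{-c_1w}$.
\end{claim}

\begin{proof}
Suppose two points of $F^\sharp$ have displacement $z\in\mathcal R_l$. The corresponding points of $F^\flat$ have displacement $v^{-1}zv'$ with $v,v'\in\mathcal C_j$. This lies in $B(t(j,l)+b\one)$. Applying Lemma~\ref{lem:proj} $w$ times puts it in $B(t(j,l)+b\one-we_\alpha)$, which contradicts Claim~\ref{cl:rectangle}. So $F^\sharp$ has no displacement in any $\mathcal R_l$.
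\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crossing}]
Put $\theta=e^{-c_1w/2}$. There are at most $R$ values of $j$. For each of them, start from $E$ and successively remove $(\alpha,\tau(j),2w)$-flat subsets of probability at least $\theta$, for as long as possible. This produces a family $\mathcal F_j$ of at most $1/\theta$ flat sets and a remainder $E_j$. If $\PP(E_j)\geq\PP(E)/2R$ for some $j$, take $E'=E_j$ and $\tau=\tau(j)$.

Otherwise, remove from $E$ all the $E_j$, and all the sets $F\setminus F^\flat$ and $F^\sharp$ with $F\in\bigcup_j\mathcal F_j$. By Lemma~\ref{lem:proj}, Claim~\ref{cl:sharp} and \eqref{eq:w}, the remaining set $E''$ satisfies
\[
 \PP(E'')\geq\tfrac12\PP(E)-2R\theta^{-1}e^{-c_1w}\geq\tfrac13\PP(E).
\]
Suppose that $\omega,\omega'\in E''$ have displacement in $\mathcal C_j$. Then $\omega'\in F^\flat$ for some $F\in\mathcal F_j$, so $\omega\in F^\sharp$, which is impossible. Hence $\PP(E'')\leq e^{-c_1w}$. This contradicts $\PP(E)\geq R^{-C}$.
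\end{proof}

\section{Almost invariance and the Nevo--Zimmer dichotomy}\label{sec:nz}

We prove Lemma~\ref{lem:flat}. Let $t^*$ have coordinates $t^*_\alpha=\tau^\alpha_\alpha$, and put $\mathcal B=t^*+[-2w,w]^\Delta$. Let $\bar\nu$ be the law of $ya_b$, where $\omega$ has law $\PP(\,\cdot\mid E)$ and $b$ is independent and uniform in $\mathcal B$.

\subsection{Conditioning preserves almost invariance}

A sequence of functions $\Phi$ on the spaces $Y$ is \emph{equicontinuous} if $\sup_y|\Phi(yg)-\Phi(y)|\to0$ as $g\to e$, uniformly along the sequence.

\begin{lemma}\label{lem:invariance}
If $|\Phi|\leq1$ is equicontinuous and $g\in AN$, then $\int(\Phi(yg)-\Phi(y))\,d\bar\nu\to0$.
\end{lemma}

\begin{proof}
The set of $g$ for which this holds for all $\Phi$ is a group. It contains $A$ because $w\to\infty$. It remains to treat $g=\exp Z$, with $Z\in\g_{-\chi}$ and $\chi\in\Sigma^+$. Fix $\eta>0$. Since $\log(1/\PP(E))=o(w)$, it suffices to show that
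\begin{equation}\label{eq:LD}
 f\Bigl\{y:\ \Bigl|\frac1{|\mathcal B|}\int_{\mathcal B}\bigl(\Phi(ya_bg)-\Phi(ya_b)\bigr)\,db\Bigr|\geq4\eta\Bigr\}\leq Ce^{-cw},
\end{equation}
where $c$ may depend on $\eta$, $g$ and the modulus of continuity.

Move the lower corner of $\mathcal B$ to the origin, which replaces $f$ by some $f_t$. By (F1), we may fix $y'$ and estimate the measure of the $x\in[0,1]$ for which $y'\exp(xZ)$ is exceptional. For $b\in[0,3w]^\Delta$ put $\Psi_b(x)=\Phi(y'\exp(xZ)a_b)$. The integrand in \eqref{eq:LD} becomes
\[
 \Delta_b(x)=\Psi_b(x+e^{-\chi(b)})-\Psi_b(x).
\]
Let $\mathsf E_i$ denote averaging over dyadic intervals of length $2^{-i}$, and put $i(b)=\lfloor\chi(b)/\log2\rfloor$. For a large constant $j$ and $i(b)\geq j$, we have
\[
 |\Delta_b-\mathsf E_{i(b)+j}\Delta_b|\leq\eta,\qquad|\mathsf E_{i(b)-j}\Delta_b|\leq\eta.
\]
The first bound holds because $\Psi_b$ is equicontinuous at scale $e^{-\chi(b)}$. The second holds because the integral of $\Delta_b$ over any interval is at most $2e^{-\chi(b)}$ in absolute value.

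We have $0\leq i(b)\leq Cw$, and each value is taken by a proportion $O(1/w)$ of the $b$. So the average of $\Delta_b$ over $b$ is within $2\eta+o(1)$ of $\sum_{i\leq Cw}\xi_i$, where $\xi_i$ is the average over $b$ of
\[
 1_{\{0\leq i(b)-j<i\leq i(b)+j\}}\,(\mathsf E_i-\mathsf E_{i-1})\Delta_b .
\]
The $\xi_i$ are martingale differences bounded by $Cj/w$. Azuma's inequality gives \eqref{eq:LD}.
\end{proof}

\subsection{The limit}

\begin{lemma}\label{lem:limit}
Fix $q,\eta>0$. Along a subsequence there are sets $S^\alpha\subseteq Y$, $\alpha\in\Delta$, such that $\bar\nu(\bigcup_\alpha S^\alpha)\geq1-\eta$ and
\begin{equation}\label{eq:thin}
 y,\,yv\in S^\alpha,\quad v\in B(0)\quad\Longrightarrow\quad|v|_\alpha<e^{-2q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Hh$ be the space of positive functions $z$ on $G$ such that $z(e)=1$ and $\log z$ is $\Lambda$-Lipschitz. It is compact and metrisable for locally uniform convergence, and $G$ acts continuously on it by $(z\cdot g)(g')=z(gg')/z(g)$. Let $h$ be the density of $\bar\nu*\psi$. By \eqref{eq:loglip}, the formula
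\[
 \Theta(y)(g)=h(yg)/h(y)
\]
defines an equivariant map $\Theta:Y\to\Hh$. For $\Phi\in C(\Hh)$, the functions $\Phi\circ\Theta$ are equicontinuous. Pass to a subsequence along which $\Theta_*\bar\nu\to\nu_1$. By Lemma~\ref{lem:invariance}, $\nu_1$ is $AN$-invariant.

Let $m_K$ be the Haar probability on $K$. Since $G=ANK$, we have $\nu'*\mu'=\nu'*m_K$ for every $AN$-invariant $\nu'$ and every right $K$-invariant probability $\mu'$. In particular $\nu_2:=\nu_1*m_K$ is the limit of $\Theta_*(h\,dy)$, and it is stationary for every bi-$K$-invariant probability. The invariance of $dy$ gives, in the limit,
\begin{equation}\label{eq:RN}
 \int\Phi(z\cdot g)\,d\nu_2(z)=\int\Phi(z)\,z(g^{-1})\,d\nu_2(z).
\end{equation}

\emph{Step 1: the constant function $1\in\Hh$ is not an atom of $\nu_2$.}
Suppose it has mass $m>0$. Let $\zeta:\Hh\to[0,1]$ be continuous and supported near $1$, with $\zeta(1)=1$. Put $\xi=\sqrt h\cdot(\zeta\circ\Theta)\in L^2(Y)$. Then $\liminf\|\xi\|_2^2\geq m$. Uniformly for $g$ in a compact Kazhdan set,
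\[
 \|\xi(\,\cdot\,g)-\xi\|_2^2\longrightarrow\int\bigl(\sqrt{z(g)}\,\zeta(z\cdot g)-\zeta(z)\bigr)^2\,d\nu_2(z).
\]
The point $1$ is fixed by $G$. So the right side tends to zero, uniformly in such $g$, as the support of $\zeta$ shrinks to $1$. By property~$(T)$, for a suitable $\zeta$ the projection of $\xi$ to the invariant vectors eventually has norm at least $\sqrt m/2$.

This is impossible if $Y$ has infinite volume. If the volume is finite, let $Y_0$ be the preimage of the ball $B_{CL}(o)$ in (F4). Then
\[
 \int_{Y\setminus Y_0}h\leq e^{-L}/\PP(E)\to0 .
\]
Choose $C_G$ so large that $\vol Y_0/\vol Y\to0$. By the Cauchy--Schwarz inequality on $Y_0$ and on its complement, the projection of $\xi$ to the constants tends to zero. This is again a contradiction.

\emph{Step 2: no nonzero $G$-invariant measure $\nu''$ satisfies $\nu''\leq\nu_2$.}
Let $\mu'$ be a bi-$K$-invariant probability with a continuous compactly supported density. Stationarity and \eqref{eq:RN} give $\int z(g^{-1})\,d\mu'(g)=1$ for $\nu_2$-almost every $z$. The map $g\mapsto\int\log z(g)\,d\nu''(z)$ is a continuous homomorphism $G\to\RR$, so it vanishes. Strict concavity of the logarithm then forces $z(g^{-1})=1$ on the support of $\mu'$, for $\nu''$-almost every $z$. Letting these supports exhaust $G$, we find that $\nu''$ is carried by $1$. By Step~1, $\nu''=0$.

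\emph{Step 3: projective factors.}
Let $\nu'$ be a typical $AN$-ergodic component of $\nu_1$. An invariant Borel set has the same measure for $\nu'$ and for $\nu'*m_K$. Hence $\nu'*m_K$ is an ergodic stationary measure, and by Step~2 it is not invariant. Theorem~\ref{thm:NZ} gives an equivariant map $\pi$ to $Q_\alpha\backslash G$ for some $\alpha$, defined on an invariant set of full $\nu'$-measure.

The measure $\pi_*\nu'$ is $AN$-invariant. By Poincar\'e recurrence it is carried by the finitely many fixed points of $A$. It is therefore carried by the unique fixed point of $N$, which is the identity coset. Let $Z'$ be the fibre of $\pi$ over this coset. Then $\nu'(Z')=1$, and
\begin{equation}\label{eq:fibre}
 z,\,z\cdot v\in Z',\quad v\in U\quad\Longrightarrow\quad v\in Q_\alpha\quad\Longrightarrow\quad|v|_\alpha=0.
\end{equation}

\emph{Step 4: assembling the components.}
Call a subset of $\Hh$ \emph{$\alpha$-thin} if it satisfies the analogue of \eqref{eq:thin}. Since $B(0)$ is compact and the inequality is strict, every compact $\alpha$-thin set has an open $\alpha$-thin neighbourhood. It can be taken to be a finite union of sets from a fixed countable base. Enumerate all pairs $(O_i,\alpha_i)$ in which $O_i$ is such a finite union and is $\alpha_i$-thin.

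Let $\mathsf e(z)$ be the limit of the empirical measures of $z\cdot a_{s\one}$, $0\leq s\leq S$, as $S\to\infty$. This gives the ergodic decomposition of $\nu_1$, and of each $\nu'$, for this flow. The forward orbits of $z$ and $z\cdot v$ are asymptotic for $v\in U$, so $\mathsf e(z\cdot v)=\mathsf e(z)$.

For $\nu'$-almost every $z$ we have $\mathsf e(z)(Z')=1$. By \eqref{eq:fibre} and inner regularity, there is then an $i$ with $\mathsf e(z)(O_i)>1-\eta/3$. Let $i(z)$ be the least such index. It is defined $\nu_1$-almost everywhere and depends only on $\mathsf e(z)$. The Borel sets
\[
 Z^\alpha=\{z:\ z\in O_{i(z)},\ \alpha_{i(z)}=\alpha\}
\]
are $\alpha$-thin, because $i(z)$ is constant on $U$-orbits. Their union has $\nu_1$-measure at least $1-\eta/3$.

Pass to compact subsets of the $Z^\alpha$, losing at most $\eta/3$ in total, and then to open $\alpha$-thin neighbourhoods $O^\alpha$. By weak convergence, the sets $S^\alpha=\Theta^{-1}(O^\alpha)$ eventually have the required properties.
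\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat}}

We choose constants in the following order: a small $\eta$; then $\eta'=\eta^r/2r$; then an integer $q_0$ with $(1-\eta'/2)^{q_0}\leq\eta$; and finally a large integer $q$. Apply Lemma~\ref{lem:limit} with $q$, and with $\eta^r/4$ in place of $\eta$. For $\omega\in E$ put
\[
 \mathcal G^\alpha(\omega)=\{b\in\mathcal B:\ ya_b\in S^\alpha\}.
\]
For at least half of $E$, these sets together miss less than a proportion $\eta^r/2$ of $\mathcal B$.

\emph{Choice of the root.}
Call a value $s$ of the coordinate $b_\alpha$ \emph{bad} for $\omega$ if $\mathcal G^\alpha(\omega)$ fills less than a proportion $\eta'$ of the slice $\{b_\alpha=s\}$. Suppose that, for every $\alpha$, a proportion at least $\eta$ of the values are bad. The product of the bad sets then contains an uncovered part of proportion at least $\eta^r-r\eta'=\eta^r/2$. Consequently there are $\alpha$ and $E_1\subseteq E$, with $\PP(E_1)\geq\PP(E)/2r$, such that for $\omega\in E_1$ a proportion less than $\eta$ of the values of $b_\alpha$ are bad.

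\emph{Sampling.}
Put $J=\lceil(2w+1)/q\rceil$ and $s_i=t^*_\alpha+1-iq$. The \emph{blocks} $[s_i,s_i+q]$, $0\leq i<J$, lie in the range of $b_\alpha$. For $\omega\in E_1$, at most $3\eta J$ blocks consist mostly of bad values.

For each block, choose $q_0$ points $b\in\mathcal B$ independently and uniformly, subject to $b_\alpha$ lying in the block. Say that the block is \emph{hit} for $\omega$ if one of these points lies in $\mathcal G^\alpha(\omega)$, and \emph{missed} otherwise. The expected number of missed blocks is at most $4\eta J$. So the points can be fixed in such a way that, for at least half of $E_1$, at most $8\eta J$ blocks are missed.

Record for each block either that it is missed or the first point that hits it. There are at most $(q_0+1)^J$ records. Let $E_2$ be the most likely class of points of this half of $E_1$ with a common record.

\emph{Colouring the missed blocks.}
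For each missed block $i$, partition $U_\alpha$ into Borel cells of diameter at most $e^{s_i-q}$ for the left-invariant quasi-distance defined by $|\cdot|_\alpha$, using a maximal separated set. By comparison of volumes, each cell lies within $e^{s_i}$ of at most $e^{Cq}$ cells. So we can colour the cells with $e^{Cq}$ colours in such a way that distinct cells of the same colour are more than $e^{s_i}$ apart. Give $(y_0,u)$ the colour of the image of $u$ in $U_\alpha$.

Let $F\subseteq E_2$ be the most likely class on which all these colours are constant. Then
\[
 \PP(F)\geq\frac{\PP(E)}{4r}\,(q_0+1)^{-J}e^{-8C\eta qJ}\geq e^{-\kappa w}
\]
eventually, provided that $\eta$ and $q^{-1}\log(q_0+1)$ are small in terms of $\kappa$.

\emph{Flatness.}
Let two points of $F$ have displacement $v\in B(\tau^\alpha+\one)$. We show by induction that $|v|_\alpha\leq e^{s_i}$ for $0\leq i\leq J$. This is clear for $i=0$. If block $i$ is missed, the inductive step follows from the colouring.

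Otherwise, the block is hit by the same $b$ for both points. For $\beta\neq\alpha$ we have $(b_\beta-\tau^\alpha_\beta)/w\to\infty$, while $b_\alpha-\tau^\alpha_\alpha\geq-2w$. So $\chi(b)\geq\chi(\tau^\alpha+\one)$ for every positive root $\chi$ not proportional to $\alpha$. Since also $|v|_\alpha\leq e^{s_i}\leq e^{b_\alpha}$, we get $v\in B(b)$. Applying \eqref{eq:thin} to $ya_b$ and $a_b^{-1}va_b$ gives
\[
 |v|_\alpha\leq e^{b_\alpha-2q}\leq e^{s_{i+1}}.
\]
Finally $s_J\leq\tau^\alpha_\alpha-2w$, so $F$ is $(\alpha,\tau^\alpha,2w)$-flat. \qed

\section{Deriving the consequences}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
We may assume $C_G\geq1$. Apply Theorem~\ref{thm:A} with $R'=R/C_G$ and $\eps'=\min\{\eps,1/10\}$. For small $c$, the bound $(R')^{C_{\eps'}T/R'}$ is less than $2$ when $T=cR/\log R$, and at most $R^\delta$ when $T=cR$. Each of (a), (b), (c) and $x\in B_R(o)$ then fails with probability at most $1/10$.
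\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Put $R'=(\log V)/2C_G$, so that the first alternative of Theorem~\ref{thm:A} is excluded. By Theorem~\ref{thm:GLM}, the basepoints with $\iota<e^{-R'}$ have normalised volume at most $Ce^{-\varkappa R'}$. For every other basepoint, and for small $c$, properties (a)--(c) hold with $\nu^o_{R'}$-probability at least $1-\eps/2$, as in the previous proof. Haar measure is invariant under convolution, so the average of $\nu_{R'}^o$ over $o\in M$ is the normalised volume. The corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
Let $p_t$ be the bi-$K$-invariant heat kernel. We use two known facts. First, by the estimates of \cite{AJ} (see \cite[Appendix B]{GMSY}), the Cartan projection of $p_t$ has density comparable to $t^{-r/2}$ on the cube $\Qq$ of side $b\sqrt t$ centred at $2t\rho$, with constants depending on $b$. For large $b=b(\eps)$, it gives mass at least $1-\eps/2$ to the concentric cube $\Qq'$ of half the side. Second, \eqref{eq:drift} holds with $p_{N_0}$ in place of $\mu$, for some $N_0$ and sufficiently small $\varkappa$ \cite[Appendix C]{GMSY}.

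Take $\nu_0=\delta_o$, the cube $\Qq$, and parameters $(b\sqrt t,Ct)$. For $t\geq C\log(1/\iota)$, the second fact bounds $\int\Ii^{-\varkappa}\,d(\delta_o*p_t)$ by a constant. Since $\mu_\Qq\leq C_bp_t$, the resulting average $f$ is admissible for large $t$.

The density of $\mu_\Qq$ at $ka_sk'$ is comparable to $|\Qq|^{-1}e^{-2\rho(s)}$ for $s\in\Qq$. Hence $\psi*\mu_\Qq\geq c\mu_{\Qq'}$. So the heat distribution gives any subset of $M$ mass at most $\eps/2$ plus $C_b$ times its mass under the projection of $f$. Apply Theorem~\ref{thm:main} with $\eps/2C_b$ in place of $\eps$.
\end{proof}

\appendix
\section{Polynomial and volume estimates}\label{app}

We use the Remez inequality \cite{BG} in the following form. Let $N_0$ be a compact neighbourhood of $e$ in $N$, and let $\mathcal V$ be a finite-dimensional normed space of polynomial maps from $N$ to a Euclidean space. Then
\begin{equation}\label{eq:remez}
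 |\{n\in N_0:\ \|F(n)\|<\eta\|F\|\}|\leq C\eta^c\qquad(F\in\mathcal V,\ \eta>0).
\end{equation}

\begin{lemma}\label{lem:poly}
Let $S\geq1$, $\sigma\in G_S$ and $\alpha\in\Delta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $S'\geq S$. For $n\in N_0$ outside a set of measure $Ce^{-S'}$, we have $n^{-1}\sigma\in UP$, and both factors have length at most $CS'$.
\item There are a representation $V$ of $G$, an $N$-fixed vector $\xi\in V$ whose line has stabiliser $Q_\alpha$, and a linear map $\pr:V\to V$ with $\pr(u\xi)=X_\alpha(u)\xi$ for $u\in U$, such that
\[
 |\{n\in N_0:\ \|\pr(n^{-1}\xi')\|<\eta\dist(\xi',\RR\xi)\}|\leq C\eta^c\qquad(\xi'\in V,\ \eta>0).
\]
\item If $\|\Ad\sigma-1\|\geq e^{-S}$, $j\geq0$ and $a=a_{je_\alpha}$, then
\[
 |\{n\in N_0:\ a^{-1}n^{-1}\sigma na\in G_S\}|\leq e^{CS-cj}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a proper parabolic $Q\supseteq P$, let $\xi$ be a unit vector spanning the top exterior power of the nilradical of $\operatorname{Lie}Q$. Let $V$ be the $G$-module it generates, with an inner product making the weight spaces orthogonal. The line $\RR\xi$ has stabiliser $Q$. Since $V$ is generated from $\xi$ by $\operatorname{Lie}U$, this line is the lowest weight space. By complete reducibility, $V$ is irreducible. An $N$-fixed weight vector generates a submodule with no lower weights, so the $N$-fixed vectors form the line $\RR\xi$.

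(i) Take $Q=P$. The kernel of $\xi'\mapsto(n\mapsto\langle n^{-1}\xi',\xi\rangle)$ is $N$-invariant and does not contain $\xi$, so it is zero. Since $\|\sigma\xi\|\geq e^{-CS}$, \eqref{eq:remez} gives $|\langle n^{-1}\sigma\xi,\xi\rangle|\geq e^{-CS'}$ outside a set of measure $Ce^{-S'}$. By the Bruhat decomposition, $n^{-1}\sigma=up$ with $u\in U$, $p\in P$, and
\[
 u\xi=n^{-1}\sigma\xi/\langle n^{-1}\sigma\xi,\xi\rangle .
\]
The map $Z\mapsto Z\xi$ is injective on $\operatorname{Lie}U$. By induction on the height, the coordinates $X_\chi(u)$ are therefore polynomials in $u\xi$. So $|u|\leq CS'$, and hence $|p|\leq CS'$.

(ii) Take $Q=Q_\alpha$, and let $\pr$ be the projection to the weight space $\g_\alpha\xi$. By \eqref{eq:remez} it suffices to show that the kernel $\mathcal K$ of $\xi'\mapsto(n\mapsto\pr(n^{-1}\xi'))$ equals $\RR\xi$. It is $AN$-invariant and contains $\xi$. If it were larger, it would contain a weight vector $\xi'\notin\RR\xi$ which is $N$-fixed modulo $\RR\xi$. Then $0\neq\g_{-\beta}\xi'\subseteq\RR\xi$ for some simple root $\beta$, so $\xi'\in\g_\beta\xi$. This space is zero unless $\beta=\alpha$. Thus $\pr(\xi')=\xi'\neq0$, a contradiction.

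(iii) Let $G$ act on $\End(\g)$ by conjugation, and let $\pr_-$ be the projection to the negative eigenspaces of $e_\alpha\in\mathfrak a$. Let $\mathcal K$ be the space of all $\mathcal E$ such that $\pr_-(n^{-1}\mathcal En)=0$ for every $n\in N$. The kernel of $\pr_-$ is $P^+$-invariant, and $NP^+$ is dense in $G$. So $\mathcal K$ is a $G$-submodule on which $e_\alpha$ has no negative eigenvalue. As $e_\alpha$ has trace zero on $\mathcal K$, it acts trivially. Since $G$ is simple, $\mathcal K$ commutes with $\ad\g$.

The identity $[\Ad\sigma,\ad Z]=\ad(\Ad(\sigma)Z-Z)\Ad\sigma$ now gives $\dist(\Ad\sigma,\mathcal K)\geq e^{-CS}$. Conjugation by $a^{-1}$ expands the image of $\pr_-$ by at least $e^j$. So the condition in (iii) forces $\|\pr_-(\Ad(n^{-1}\sigma n))\|\leq e^{CS-j}$, and \eqref{eq:remez} applies.
\end{proof}

\begin{lemma}\label{lem:shell}
For every $\eps>0$ there is $c_0$ such that, for all $T>0$, the points $ka_tK$ with $t\geq0$ and $2\rho(t)<2\|\rho\|T-c_0$ make up at most an $\eps$-fraction of $B_T(K)\subset X$.
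\end{lemma}

\begin{proof}
For bounded $T$ the set is empty once $c_0$ is large. In polar coordinates the volume density is at most $Ce^{2\rho(t)}$, and it is at least $ce^{2\rho(t)}$ at distance at least $1$ from the walls. So for large $T$ the ball has volume at least $cT^{(r-1)/2}e^{2\|\rho\|T}$. The slice $\{\|t\|\leq T,\ 2\rho(t)=2\|\rho\|T-s\}$ is an $(r-1)$-dimensional ball of radius at most $C\sqrt{sT}$. The fraction in question is therefore at most $C\int_{c_0}^\infty s^{(r-1)/2}e^{-s}\,ds$.
\end{proof}

\end{document}
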